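\documentclass[12pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[shortlabels]{enumitem}
\usepackage[breaklinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}\mathrm{P}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\br}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ext}{Ext}

\title{\normalsize\textbf{DOUBLE POINTS OF PROJECTIONS AND EXOTIC $2\ell$-SPHERES THAT DO NOT EMBED IN $\R^{3\ell-2}$}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
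We show that for $n=2^j\geq 16$ the smallest Euclidean space in which all homotopy $n$-spheres embed smoothly has dimension $3n/2-1$. This proves the conjecture that Haefliger's embedding bound $\lfloor 3n/2\rfloor+2$ is almost sharp for homotopy spheres. We compare the double points of a projection with tangential data. For Mahowald's exotic spheres, the discrepancy is an unstable Adams differential, which we compute. As a consequence, for infinitely many $d$ there is a closed parallelizable $d$-manifold that does not embed in $\R^{(3d-7)/2}$.
\end{abstract}

\section{Introduction}\label{s:intro}

A \textit{homotopy $n$-sphere} is a closed oriented smooth manifold $\Sigma$ homotopy equivalent to $S^n$. For $n\geq5$, these manifolds form a finite abelian group $\Theta_n$. Each of them embeds piecewise linearly in $\R^{n+1}$. Each is stably parallelizable \cite{KM}, so it also immerses smoothly in $\R^{n+1}$ \cite{Hir}. Smooth embeddings need more room. Let $s(n)$ be the least $m$ such that every homotopy $n$-sphere embeds smoothly in $\R^m$. Haefliger \cite{Hae61} proved in 1961 that
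\begin{equation}\label{eq:hae}
s(n)\leq \lfloor 3n/2\rfloor+2.
\end{equation}
By work of Bo\'echat \cite{Boe}, one dimension can be saved when $4$ divides $n$.

Levine \cite{Lev} reduced the embedding problem for homotopy spheres to homotopy theory. Hsiang, Levine and Szczarba \cite{HLS} then found that the exotic $16$-sphere has non-trivial normal bundle in $\R^{29}$. Mahowald's elements $\eta_j\in\pi^s_{2^j}$ \cite{Mah} extend this example to all dimensions $2^j\geq16$. These examples show that a normal bundle can be forced to be non-trivial, but they do not decide in which codimensions an embedding exists. It has been conjectured that \eqref{eq:hae} is almost sharp; see the discussion after Theorem~2.5 in Skopenkov's survey \cite{Sko}. We prove that
\begin{equation}\label{eq:main}
s(n)=3n/2-1\qquad\text{for } n=2^j,\ j\geq4.
\end{equation}
Thus Haefliger's bound is attained to within three dimensions infinitely often. We know of no earlier lower bound on $s(n)-n$ that grows linearly along a sequence of dimensions.

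A related problem concerns parallelizable manifolds, which also immerse in codimension one. A conjecture usually attributed to Hirsch predicts that a parallelizable $d$-manifold embeds in dimension about $3d/2$. Hsiang and Szczarba \cite{HS} constructed examples that need codimension about $2\log_2d$. Our examples need codimension greater than $(d-7)/2$. We do not prove Hirsch's conjecture, but we show that its bound could be lowered by at most an additive constant.

Our setting resembles that in the work of Gauniyal and Turchin \cite{GT} on knots $S^{2\ell-1}\hookrightarrow\R^{3\ell}$. They use the compression theorem \cite{RS} to make the projection of a knot an immersion. For even $\ell$, they then recover the Haefliger invariant from two kinds of data: the double point set and the Smale invariant. Knots enter our problem because the obstruction to smoothing an embedding $\Sigma^{2\ell}\hookrightarrow\R^m$ at its last point is a knot $S^{2\ell-1}\hookrightarrow S^{m-1}$, see \cite{Hae66}. For $m=3\ell-2$, this knot has codimension three less than those in \cite{GT}, and it has finite order. Their numerical formula therefore does not apply, but a similar comparison of the two kinds of data does. We project $\Sigma$ to an immersion, take the bordism class of its double point manifold, and ask whether this class comes from a Smale invariant. We answer this question with the Massey--Peterson spectral sequence of a Stiefel manifold.

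\medskip

\textbf{Outline of the paper:} In Section~\ref{s:double}, we recall the double point class of a projection and express Levine's embedding criterion in terms of it.

In Section~\ref{s:tang}, we study the classes that come from Smale invariants. The main computation is Theorem~\ref{t:stiefel}, which says that a certain homomorphism between homotopy groups of Stiefel manifolds is zero.

In Section~\ref{s:dim}, Theorem~\ref{t:lower} gives the lower bound in \eqref{eq:main} and Theorem~\ref{t:upper} gives the upper bound. Corollary~\ref{c:par} treats parallelizable manifolds.

In Appendix~\ref{s:app}, we deduce a bound on the Gromoll filtration of Mahowald's spheres.

\medskip

\textbf{Notation:} From now on, all embeddings are smooth. We write $F_k$ for the monoid of based degree one self-maps of $S^k$, and $G_k$ for the monoid of unbased degree one self-maps of $S^{k-1}$. Thus $SO_k\subset G_k\subset F_k\subset G_{k+1}$. The union $F$ of these monoids has $\pi_nF=\pi_n^s$ for $n>0$. We set
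$$V_k=SO/SO_k,\qquad P_k=\RP^\infty/\RP^{k-1},\qquad Q=\Omega^\infty\Sigma^\infty .$$
Homology and cohomology have coefficients in $\Z_2=\Z/2$ unless stated otherwise, and $A$ is the Steenrod algebra. The module $M_k=\widetilde H^*P_k$ has basis $x^m$, $m\geq k$, with dual basis $e_m$.

\section{The double point class and the embedding criterion}\label{s:double}

The results of this section are classical or follow formally from classical ones.

\subsection{The double point class}

Let a framed manifold $N^n\subset\R^{n+L}$ represent $\alpha\in\pi_n^s$, and let $k\geq2$. By the compression theorem \cite{RS}, an isotopy makes the last $L-k$ framing vectors parallel to the last $L-k$ coordinate axes. Projection along these axes gives a framed immersion $f\colon N\looparrowright\R^{n+k}$. For generic $f$, the pairs of distinct points with the same image form a closed $(n-k)$-manifold with a free involution. It plays the role of the Gauss diagram in \cite[Section~2]{GT}. The stable normal bundle of the quotient is $k$ times the line bundle of the double cover, so the quotient has a bordism class
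$$\delta_k(\alpha)\in\pi_n^s(P_k).$$
We call it the \textit{double point class}. It is the stable Hopf invariant of $\alpha$, see \cite{KS,CR}. We use the following homotopical form of this construction.

\begin{proposition}\label{p:hopf}
There are maps $\delta_k\colon F/F_k\to QP_k$ that commute up to homotopy with the projections $F/F_k\to F/F_{k+1}$ and $QP_k\to QP_{k+1}$. The map $\delta_k$ induces a $2$-local isomorphism on $\pi_i$ for $i<3k$.
\end{proposition}

\begin{proof}
We recall the construction from \cite{Cra,CR}. Consider the space of stable $\Z_2$-maps $\phi\colon S^k\to S^k\wedge S^k$ together with a homotopy from the geometric fixed point map of $\phi$ to the identity. Take the diagonal as base point. By isotropy separation, this space is
$$\Omega^kQ\big((S^k\wedge S^k)_{h\Z_2}\big)\simeq QP_k.$$
The monoid $F$ acts on it by $\phi\mapsto(g\wedge g)\phi g^{-1}$, and $F_k$ fixes the diagonal. The orbit map is $\delta_k$. Smashing with the diagonal of $S^1$ gives the compatibility in $k$.

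Filter the source by the spaces $F_m/F_k$ and the target by the spaces $Q(\RP^{m-1}/\RP^{k-1})$. The induced map
$$\pi_i(F_{m+1},F_m)=\pi_{i+m}(\Omega S^{m+1},S^m)\longrightarrow\pi_i^s(S^m)$$
is the James--Hopf invariant, with values in $\pi_{i+m+1}S^{2m+1}$, followed by stabilization; see \cite{BS,Kuh}. The James--Hopf invariant is a $2$-local isomorphism \cite{Jam57}. Stabilization is bijective for $i<3m$ and onto for $i=3m$. The five lemma finishes the proof.
\end{proof}

\subsection{Tangential classes and embeddings}

The Smale invariant of an immersion $S^n\looparrowright\R^{n+k}$ lies in $\pi_nV_k$. Let
$$\tau_k\colon V_k\longrightarrow F/F_k\xrightarrow{\ \delta_k\ }QP_k$$
be the composite. We call a class in $\pi_n^s(P_k)$ \textit{tangential} if it lies in the image of $\pi_nV_k$ under $\tau_k$.

\begin{proposition}\label{p:crit}
Let $n\geq8$ be divisible by $4$, let $k\geq2$, and let a framed homotopy sphere $\Sigma$ represent $\alpha\in\pi_nF$.
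\begin{enumerate}[(a)]
\item $\Sigma$ embeds in $\R^{n+k+1}$ if and only if the image of $\alpha$ in $\pi_n(F,F_k)$ comes from $\pi_n(SO,SO_k)=\pi_nV_k$.
\item If $n<3k$ and the order of $\alpha$ is a power of $2$, this holds if and only if $\delta_k(\alpha)$ is tangential.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Theta^{n+q,n}$ be the group of concordance classes of homotopy $n$-spheres in $S^{n+q}$. For $q\geq3$ and our values of $n$, Levine's exact sequence \cite{Lev} reads
$$0\longrightarrow\Theta^{n+q,n}\longrightarrow\pi_n(G_q,SO_q)\longrightarrow\Z .$$
It is natural in $q$. For large $q$, the first group is $\Theta_n$, and $\Sigma$ maps to the image of $\alpha$ in $\pi_n(F,SO)$, up to sign. Hence $\Sigma$ embeds in codimension $q$ exactly when this image lifts to $\pi_n(G_q,SO_q)$.

The fibrations of $G_{k+1}$ and $SO_{k+1}$ over $S^k$ give $\pi_n(G_{k+1},SO_{k+1})=\pi_n(F_k,SO_k)$. Now use the exact sequences of the triples $(F,SO,SO_k)$ and $(F,F_k,SO_k)$. Both Levine's condition for $q=k+1$ and the condition in (a) say that, in $\pi_n(F,SO_k)$, the class $\alpha$ is a sum of a class from $\pi_n(SO,SO_k)$ and a class from $\pi_n(F_k,SO_k)$. This proves (a).

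The condition in (a) implies that $\delta_k(\alpha)$ is tangential. Conversely, if $\delta_k(\alpha)$ is tangential and $n<3k$, then some odd multiple of $\alpha$ satisfies the condition, by Proposition~\ref{p:hopf}. This gives (b).
\end{proof}

We also need some standard facts about $V_k$, see \cite{Bor,Jam76}. The reflection map $P_k\to V_k$ is $2k$-connected, and $V_k\to F/F_k$ is an isomorphism on $\pi_k$. For $m\geq k$, let $x_m\in H^mV_k$ be the pullback of the generator of $H^mV_m$. The products of distinct classes $x_m$ form a basis of $H^*V_k$, and $Sq^tx_m=\binom mt x_{m+t}$. In other words, $H^*V_k$ is the free unstable algebra on the unstable module $M_k$.

Let $y_m\in H^m(QP_k)$ be the class induced by $x^m$. Then
\begin{equation}\label{eq:tau}
\tau_k^*\,y_m=x_m .
\end{equation}
Indeed, compatibility in $k$ reduces this to the case $k=m$, and $\tau_m$ is a $2$-local isomorphism on the first non-zero homotopy group.

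\section{An obstruction to being tangential}\label{s:tang}

Throughout this section,
$$n=2\ell=2^j,\qquad j\geq4,\qquad k=\ell-3.$$

\subsection{The stable and unstable lambda complexes}

The \textit{lambda algebra} $\Lambda$ \cite{Six} is the differential algebra over $\Z_2$ with generators $\lambda_i$, $i\geq0$, and
\begin{equation}\label{eq:lambda}
\lambda_i\lambda_{2i+1+m}=\sum_{t\geq0}\binom{m-t-1}{t}\lambda_{i+m-t}\lambda_{2i+1+t},
\qquad
d\lambda_i=\sum_{t\geq1}\binom{i-t}{t}\lambda_{i-t}\lambda_{t-1}.
\end{equation}
Here $m\geq0$, and $\binom ab=0$ if $a<b$. In particular,
$$\lambda_0\lambda_1=0,\qquad \lambda_1\lambda_3=0,\qquad \lambda_0\lambda_3=\lambda_2\lambda_1 .$$
The monomials $\lambda_{i_1}\cdots\lambda_{i_s}$ with $i_{r+1}\leq2i_r$ for all $r$ form a basis. Those with $i_1<m$, together with $1$, span a subcomplex $\Lambda(m)$. We define complexes
$$\sC_k=\bigoplus_{m\geq k}e_m\Lambda,\qquad
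\sU_k=\bigoplus_{m\geq k}e_m\Lambda(m),\qquad
\sD_k=\sC_k/\sU_k .$$
The differential is given by the Leibniz rule and
\begin{equation}\label{eq:de}
de_m=\sum_{t\geq1}\binom{m-t}{t}e_{m-t}\lambda_{t-1},
\end{equation}
where $e_m=0$ for $m<k$. The monomial $e_m\lambda_{i_1}\cdots\lambda_{i_s}$ has \textit{length} $s$ and \textit{degree} $m+i_1+\dots+i_s$. We write $H^s_r$ for homology in length $s$ and degree $r$. Note that $de_{n-1}=de_{\ell-1}=0$. Right multiplication by $\lambda_1$ is a chain map on all three complexes.

We use the following published results.

\begin{enumerate}[(F1)]
\item The homology of $\Lambda$ is $\Ext_A(\Z_2,\Z_2)$ \cite{Six}. In length one, it has basis $h_i=[\lambda_{2^i-1}]$. In length two, it has basis $h_ih_r$ with $i\leq r$ and $r\neq i+1$. For such a pair with $i\geq2$, the product $h_0h_ih_r$ is non-zero unless $i=r=2$. The classes $h_0^3$, $h_1^2h_r$ for $r\geq3$, and $c_0=[\lambda_2\lambda_3^2]$ are non-zero \cite{Ada,Wan}. In the Adams spectral sequence, $d_2h_j=h_0h_{j-1}^2\neq0$ for $j\geq4$ \cite{Ada}.

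\item The homology of $\sC_k$ is $\Ext_A(M_k,\Z_2)$, the $E_2$-term of the Adams spectral sequence of $P_k$. For $P_1=\RP^\infty$, put $\hat h_i=[e_{2^i-1}]$, $i\geq1$. The group $\Ext^2_A(M_1,\Z_2)$ is spanned by the products $\hat h_ih_ah_b$ and by classes $\hat c_i$ of degree $11\cdot2^i-3$, $i\geq0$ \cite{CLM,Lin08}. The Kahn--Priddy map $\Sigma^\infty\RP^\infty\to S^0$ induces a map of Adams spectral sequences that raises filtration by one and sends $\hat h_i$ to $h_i$ \cite{Lin81}.

\item Since $V_k$ is simply connected and $H^*V_k$ is free on $M_k$, the $E_2$-term of its unstable Adams spectral sequence is $\Ext$ of $M_k$ in the category of unstable $A$-modules \cite{MP}. This is the homology of $\sU_k$ \cite{BC}. The differentials commute with multiplication by $h_1$, that is, with right multiplication by $\lambda_1$. Stabilization maps this spectral sequence to the Adams spectral sequence of $\Sigma^\infty V_k$ \cite{BK,BK2}.
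\end{enumerate}

Follow stabilization by the adjoint $\Sigma^\infty V_k\to\Sigma^\infty P_k$ of $\tau_k$. We obtain a map from the unstable spectral sequence of $V_k$ to the stable one of $P_k$. By \eqref{eq:tau}, on $E_2$ it is the forgetful map from unstable to stable $\Ext$ of $M_k$. Thus it is induced by the inclusion $\sU_k\subset\sC_k$.

\subsection{Three computations}

The first computation is known, compare \cite{CLM}.

\begin{lemma}\label{l:d2}
In the Adams spectral sequence of $P_k$, we have $d_2[e_{n-1}]=[e_{\ell-1}\lambda_{\ell-1}\lambda_0]$.
\end{lemma}

\begin{proof}
By naturality, it suffices to treat $P_1$. The class $d_2\hat h_j$ is non-zero, since it maps to $d_2h_j$. It has length two and degree $2^j-2$. No $\hat c_i$ has this degree. The product $\hat h_ih_ah_b$ has this degree only if $2^i+2^a+2^b=2^j+1$. Since $i\geq1$, this forces $i=j-1$ and $\{a,b\}=\{0,j-1\}$.
\end{proof}

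\begin{lemma}\label{l:stable}
We have $H^0_n(\sC_k)=0$ and $H^2_n(\sC_k)=0$. The group $H^1_n(\sC_k)$ is $\Z_2$, generated by $e_{n-1}\lambda_1$.
\end{lemma}

\begin{proof}
Filter $\sC_k$ by the index $m$ of $e_m$. The resulting spectral sequence starts with $\bigoplus_m e_m\otimes\Ext_A(\Z_2,\Z_2)$. Write $\partial_r$ for its differential that lowers $m$ by $r$. By \eqref{eq:de}, $\partial_1$ is multiplication by $h_0$ for even $m$ and is zero for odd $m$.

In length zero, $\partial_1e_n=e_{n-1}h_0\neq0$.

In length one, the classes of degree $n$ are $e_mh_i$ with $m=n+1-2^i$ and $i<j$. We have $\partial_1(e_nh_0)=e_{n-1}h_0^2\neq0$ and $e_{n-1}h_1=\partial_2e_{n+1}$. If $i\geq3$, then $m\equiv1\pmod 8$ and $m>\ell$. In this case $\partial_2(e_mh_i)=e_{m-2}h_1h_i$, which is non-zero because $h_1h_i$ is not divisible by $h_0$. Only $e_{n-3}h_2$ remains, so $H^1_n(\sC_k)$ has order at most two. The cycle $e_{n-1}\lambda_1$ differs from the only non-zero boundary in this bidegree,
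\begin{equation}\label{eq:top}
de_{n+1}=e_{n-1}\lambda_1+e_{n-3}\lambda_3+\cdots .
\end{equation}
Hence it is a generator.

In length two, the classes of degree $n$ are $e_mh_ih_r$ with $m=n+2-2^i-2^r\geq k$, where $i\leq r<j$ and $r\neq i+1$. There is at most one such class for each $m$. We show that none survives.
\begin{enumerate}[(1)]
\item If $i=r=0$, then $\partial_1(e_nh_0^2)=e_{n-1}h_0^3\neq0$.
\item If $i=0$ and $r\geq2$, then $m$ is odd and the class equals $\partial_1(e_{m+1}h_r)$.
\item If $i\geq2$ and $(i,r)\neq(2,2)$, then $m$ is even, so $m>k$. The class is sent by $\partial_1$ to $e_{m-1}h_0h_ih_r\neq0$.
\item If $i=r=1$, then the class is $e_{n-2}h_1^2=\partial_2(e_nh_1)$.
\item If $i=1$ and $r\geq3$, then $8$ divides $m$ and $m\geq\ell$. The class is sent by $\partial_2$ to $e_{m-2}h_1^2h_r$. This is not in the image of $\partial_1$, since $m-2$ is even.
\item If $i=r=2$, then $m=n-6$ and $de_m=e_{n-7}\lambda_0+e_{n-9}\lambda_2+\cdots$. Note that $n-9\geq k$. Since $\lambda_0\lambda_3^2=\lambda_2\lambda_1\lambda_3=0$, we get $\partial_3(e_mh_2^2)=e_{n-9}c_0$. A shorter differential with this target would start at $e_{n-8}h_1h_3$ or at $e_{n-7}h_0h_3$. The first is a $\partial_1$-cycle and the second is a $\partial_1$-boundary. So the target is non-zero.\qedhere
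\end{enumerate}
\end{proof}

The third computation concerns the quotient $\sD_k$. This complex measures the difference between arbitrary classes and tangential ones.

\begin{lemma}\label{l:quot}
The following hold in $\sD_k$.
\begin{enumerate}[(a)]
\item The only solution of $dv=e_{\ell-1}\lambda_{\ell-1}\lambda_0$ of length one and degree $n-1$ is $v=e_{\ell-1}\lambda_\ell$.
\item The element $e_{\ell-1}\lambda_\ell\lambda_1$ is not a boundary.
\end{enumerate}
\end{lemma}

\begin{proof}
Modulo $\Lambda(\ell-3)$, the formulas \eqref{eq:lambda} give
\begin{align*}
d\lambda_{\ell}&\equiv\lambda_{\ell-1}\lambda_0+\lambda_{\ell-2}\lambda_1,\\
d\lambda_{\ell+1}&\equiv\lambda_{\ell-1}\lambda_1+\lambda_{\ell-3}\lambda_3,\\
d\lambda_{\ell+2}&\equiv\lambda_{\ell+1}\lambda_0+\lambda_{\ell-1}\lambda_2+\lambda_{\ell-2}\lambda_3+\lambda_{\ell-3}\lambda_4,\\
d\lambda_{\ell+3}&\equiv\lambda_{\ell-1}\lambda_3,\\
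d\lambda_{\ell+4}&\equiv\lambda_{\ell+3}\lambda_0+\lambda_{\ell+2}\lambda_1+\lambda_{\ell-1}\lambda_4+\lambda_{\ell-2}\lambda_5,\\
\lambda_0\lambda_{\ell+1}&\equiv\lambda_\ell\lambda_1,\\
\lambda_0\lambda_{\ell+3}&\equiv\lambda_{\ell+2}\lambda_1+\lambda_\ell\lambda_3+\lambda_{\ell-2}\lambda_5,\\
\lambda_1\lambda_{\ell+1}&\equiv\lambda_{\ell-1}\lambda_3+\lambda_{\ell-3}\lambda_5 .
\end{align*}
Only binomial coefficients $\binom at$ with $t\leq7$ are involved. Their parity depends only on $a$ modulo $8$, and $8$ divides $\ell$. Similarly, \eqref{eq:de} gives
$$de_\ell=e_{\ell-1}\lambda_0+e_{\ell-2}\lambda_1,\qquad de_{\ell-2}=e_{\ell-3}\lambda_0,\qquad de_{\ell-1}=de_{\ell-3}=0 .$$

Abbreviate $\br{a,b}=e_{\ell+a}\lambda_{\ell+b}$ and $\br{a,b,c}=e_{\ell+a}\lambda_{\ell+b}\lambda_c$. A basis monomial of either kind is non-zero in $\sD_k$ exactly when $b\geq a\geq-3$. In length one and degree $n-1$, there are three basis elements, with
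\begin{align*}
d\br{-1,0}&=\br{-1,-1,0},\\
d\br{-2,1}&=\br{-2,-1,1}+\br{-3,0,1},\\
d\br{-3,2}&=\br{-3,1,0}+\br{-3,-1,2}+\br{-3,-2,3}+\br{-3,-3,4}.
\end{align*}
The right-hand sides are linearly independent, which proves (a).

In length one and degree $n+1$, there are four basis elements, with
\begin{align*}
d\br{0,1}&=\br{-1,0,1}+\br{-2,-1,3},\\
d\br{-1,2}&=\br{-1,1,0}+\br{-1,-1,2},\\
d\br{-2,3}&=\br{-2,-1,3}+\br{-3,2,1}+\br{-3,0,3}+\br{-3,-2,5},\\
d\br{-3,4}&=\br{-3,3,0}+\br{-3,2,1}+\br{-3,-1,4}+\br{-3,-2,5}.
\end{align*}
Consider the linear functional that adds the coefficients of
$$\br{-1,0,1},\qquad\br{-2,-1,3},\qquad\br{-3,0,3}.$$
It vanishes on all four boundaries. Its value on $\br{-1,0,1}=e_{\ell-1}\lambda_\ell\lambda_1$ is $1$. This proves (b).
\end{proof}

\subsection{The vanishing theorem}

\begin{thm}\label{t:stiefel}
For $n=2\ell=2^j$ with $j\geq4$, the projection $V_{\ell-3}\to V_{n-3}$ induces the zero map on $\pi_n$.
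\end{thm}

\begin{proof}
We first show that, in the unstable Adams spectral sequence of $V_k$,
\begin{equation}\label{eq:diff}
d_2[e_{n-1}\lambda_1]\neq0 .
\end{equation}
Let the cycle $z\in\sU_k$ represent $d_2[e_{n-1}]$. By (F3), $z\lambda_1$ represents $d_2[e_{n-1}\lambda_1]$. By comparison with $P_k$ and Lemma~\ref{l:d2}, there is $v\in\sC_k$ of length one and degree $n-1$ such that
$$z=e_{\ell-1}\lambda_{\ell-1}\lambda_0+dv .$$
Since $z$ vanishes in $\sD_k$, Lemma~\ref{l:quot}(a) shows that $v$ maps to $e_{\ell-1}\lambda_\ell$ in $\sD_k$. Since $\lambda_0\lambda_1=0$, we have $z\lambda_1=d(v\lambda_1)$.

Suppose that $z\lambda_1=dv'$ with $v'\in\sU_k$. Then $v\lambda_1+v'$ is a cycle in $\sC_k$ of length two and degree $n$. By Lemma~\ref{l:stable}, it is a boundary. Its image $e_{\ell-1}\lambda_\ell\lambda_1$ is then a boundary in $\sD_k$, contrary to Lemma~\ref{l:quot}(b). This proves \eqref{eq:diff}.

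Next, we compute $\pi_nV_{n-3}=\pi_n^s(P_{n-3})$ by the Atiyah--Hirzebruch spectral sequence. We have $H_n(P_{n-3};\Z)=0$. The classes $\eta$ on the $(n-1)$-cell and $\eta^2$ on the $(n-2)$-cell are killed, because $Sq^2x^{n-1}=x^{n+1}$ and $Sq^2x^{n-2}=x^n$. The bottom cell contributes a quotient of $\pi_3^s/2$. So the group has order at most two, and it is generated by $\nu$ on the bottom cell. This element is detected by $e_{n-3}\lambda_3$, which is not a boundary by \eqref{eq:top}. Hence it has Adams filtration exactly one.

Now suppose that $\omega\in\pi_nV_k$ has non-zero image in $\pi_nV_{n-3}$. Neither composition with a map nor stabilization lowers the Adams filtration. So $\omega$ has unstable filtration at most one. It is therefore detected by a non-zero permanent cycle in $H^0_n(\sU_k)$ or in $H^1_n(\sU_k)$. The complexes $\sU_k$ and $\sC_k$ agree in length zero, so these groups inject into the corresponding groups for $\sC_k$. By Lemma~\ref{l:stable}, the permanent cycle must be $[e_{n-1}\lambda_1]$. This contradicts \eqref{eq:diff}.
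\end{proof}

\section{The embedding dimension of homotopy spheres}\label{s:dim}

\subsection{The lower bound}

Let $n=2\ell=2^j$ with $j\geq4$. Mahowald \cite{Mah} proved that there is an element $\eta_j\in\pi_n^s$ detected by $h_1h_j$ in the Adams spectral sequence. We fix any such element. Since $4$ divides $n$, every element of $\pi_n^s$ is represented by a framed homotopy sphere \cite{KM}. Let $\Sigma_j$ be a homotopy sphere that represents $\eta_j$.

\begin{thm}\label{t:lower}
The homotopy $2\ell$-sphere $\Sigma_j$ does not embed in $\R^{3\ell-2}$.
\end{thm}

\begin{example}
The group $\Theta_{16}$ has order two \cite{KM}, so $\Sigma_4$ is the unique exotic $16$-sphere. It does not embed in $\R^{22}$. By Theorem~\ref{t:upper} below, it embeds in $\R^{23}$.
\end{example}

\begin{proof}[Proof of Theorem~\ref{t:lower}]
We use Mahowald's observation that
\begin{equation}\label{eq:origin}
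\eta_j\ \text{ is not in the image of }\ \pi_nF_{n-3}=\pi_{2n-3}S^{n-3}.
\end{equation}
Here is a proof. The homology of $\Lambda(n-3)$ is the unstable Adams $E_2$-term of $S^{n-3}$ \cite{BC}. A desuspension of $\eta_j$ would have filtration at most two. The complex $\Lambda(n-3)$ has no non-zero elements of degree $n$ and length less than two. So $h_1h_j$ would be represented by a cycle in $\Lambda(n-3)$. However, its only representatives in $\Lambda$ are
$$\lambda_{n-1}\lambda_1\qquad\text{and}\qquad\lambda_{n-1}\lambda_1+d\lambda_{n+1}=\lambda_{n-3}\lambda_3+\cdots,$$
and neither lies in $\Lambda(n-3)$.

Suppose that $\Sigma_j$ embeds in $\R^{3\ell-2}$. By Proposition~\ref{p:crit}(a), the image of $\eta_j$ in $\pi_n(F,F_{\ell-3})$ comes from a class $\omega\in\pi_nV_{\ell-3}$. The image of $\eta_j$ in $\pi_n(F,F_{n-3})$ then comes from the image of $\omega$ in $\pi_nV_{n-3}$. The latter is zero by Theorem~\ref{t:stiefel}. This contradicts \eqref{eq:origin}.
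\end{proof}

\subsection{The upper bound}

Together with Theorem~\ref{t:lower}, the next result proves \eqref{eq:main}.

\begin{thm}\label{t:upper}
If $n=2\ell$ is a positive multiple of $16$, then every homotopy $n$-sphere embeds in $\R^{3\ell-1}$.
\end{thm}

The obstruction to being tangential lies in a relative homotopy group of $\tau_k$. We compute this group from the cohomology of the mapping cone, in the spirit of Milgram's computation of Haefliger knot groups \cite{Mil}.

\begin{lemma}\label{l:free}
If $k\equiv6\pmod 8$, then $\pi_{2k+4}(QP_k,V_k)$ has no $2$-torsion.
\end{lemma}

\begin{proof}
We localize all spaces at $2$ and let $Z$ be the mapping cone of $\tau_k$. Write $D_2P_k=(P_k\wedge P_k)_{h\Z_2}$. In degrees below $3k$, there is the standard exact sequence
$$0\longrightarrow M_k\longrightarrow\widetilde H^*QP_k\longrightarrow\widetilde H^*D_2P_k\longrightarrow0,$$
in which $y_ay_b$ maps to the transfer of $x^a\otimes x^b$. The classes $y_a$ and $y_ay_b$, $a<b$, span an $A$-submodule. By \eqref{eq:tau}, this submodule maps isomorphically onto $\widetilde H^*V_k$ in this range. Hence, in degrees below $3k$, the module $\widetilde H^*Z=\ker\tau_k^*$ is isomorphic to $\widetilde H^*D_2P_k$ modulo transfers.

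Restriction to the diagonal embeds this quotient in $H^*\RP^\infty\otimes M_k=\Z_2[u]\otimes M_k$. The image is the free $\Z_2[u]$-module on the classes $\sum_iu^{m-i}Sq^ix^m=(x^2+ux)^m$. Put $w=x^2+ux$. We obtain, in degrees below $3k$,
$$\widetilde H^*Z\cong w^k\,\Z_2[u,w],\qquad Sq(u)=u+u^2,\qquad Sq(w)=w(1+u+w).$$
Since $k\geq6$, this covers all degrees up to $2k+5$.

In particular, the pair $(QP_k,V_k)$ is $(2k-1)$-connected. The space $V_k$ is $(k-1)$-connected, and $2k+4\leq3k-2$. The Blakers--Massey and Freudenthal theorems therefore give
$$\pi_{2k+4}(QP_k,V_k)\cong\pi^s_{2k+4}Z .$$
This group is infinite. Indeed, $\pi_{2k+3}SO=\Z$ and $\pi_{2k+3}SO_k$ is finite, so $\pi_{2k+3}V_k$ is infinite, while $\pi^s_{2k+3}P_k$ is finite.

Put $a=w^k$, $b=ua$ and $c=wa$. As $k\equiv6\pmod8$, we have $Sq(a)=(1+u^2+u^4+w^2)a$ through degree $2k+5$. The following table gives a basis of $\widetilde H^{2k+i}Z$.
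$$
\begin{array}{c|l|l|l}
i&&&\\ \hline
0&a&&\\
1&&b&\\
2&Sq^2a=u^2a&&c\\
3&&Sq^2b=u^3a&Sq^1c=uwa\\
4&Sq^4a=(u^4+w^2)a&Sq^3b=u^4a&Sq^2c=(u^2w+w^2)a\\
5&&Sq^4b=(u^5+uw^2)a&Sq^3c=u^3wa,\ \ Sq^2Sq^1c=uw^2a
\end{array}
$$
Moreover, $Sq^1a=Sq^3a=0$ and $Sq^1b=Sq^2a$. Thus, through degree $2k+5$, there is an exact sequence
$$0\to\Sigma^{2k}A/A(Sq^1,Sq^3)\oplus\Sigma^{2k+2}A\to\widetilde H^*Z\to\Sigma^{2k+1}A/ASq^1\to0,$$
whose submodule is generated by $a$ and $c$. This determines $\Ext$ through stem $2k+4$.

The module $A/A(Sq^1,Sq^3)$ is $H^*ku$, and its $\Ext$ in stem $4$ is a single infinite $h_0$-tower. The other two modules contribute only in stems $2k+2$ and $2k+1$. So stem $2k+4$ of the Adams $E_2$-term of $Z$ is a single $h_0$-tower. Since $\pi^s_{2k+4}Z$ is infinite, no element of the tower is hit by a differential. Multiplication by $h_0$ is therefore injective on $E_\infty$ in this stem, and the group has no $2$-torsion.
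\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:upper}]
Put $k=\ell-2$. Then $k\equiv6\pmod8$ and $n=2k+4<3k$. The elements $\alpha\in\pi_n^s$ that satisfy the condition of Proposition~\ref{p:crit}(a) form a subgroup. It suffices to show that this subgroup contains every element of prime power order.

Suppose that the order of $\alpha$ is a power of $2$. By Lemma~\ref{l:free}, $\delta_k(\alpha)$ maps to zero in $\pi_n(QP_k,V_k)$. So it is tangential, and Proposition~\ref{p:crit}(b) applies.

Suppose that the order of $\alpha$ is a power of an odd prime $p$. We show that $\alpha$ comes from $\pi_nF_{\ell-3}$, so that it vanishes in $\pi_n(F,F_k)$. It is enough to check that
$$\pi_n(F_{2m+1},F_{2m-1})=\pi_{n+2m-2}W_m$$
is $p$-locally zero for all $m\geq n/4-1$. Here $W_m$ is the homotopy fiber of the double suspension $S^{2m-1}\to\Omega^2S^{2m+1}$. At $p$, the space $W_m$ consists of the Moore space $S^{2pm-3}\cup_pe^{2pm-2}$ and cells of dimension at least $4pm-5$ \cite{Tod}. Our group lies $n+1-2(p-1)m$ degrees above the bottom cell. For $p\geq5$, this number is at most $9-n<0$. For $p=3$, it is $5$, $1$, or negative. These degrees are in the stable range, and the mod $3$ Moore spectrum has $\pi_1=\pi_5=0$.
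\end{proof}

\subsection{Parallelizable manifolds}

\begin{cor}\label{c:par}
Let $n=2\ell=2^j$ with $j\geq4$, and let $1\leq r\leq\ell$. The manifold $\Sigma_j\times(S^1)^r$, of dimension $d=n+r$, is parallelizable and does not embed in $\R^{d+\ell-3}$. In particular, for $d=2^j+1$ there is a closed parallelizable $d$-manifold that does not embed in $\R^{(3d-7)/2}$.
\end{cor}

\begin{proof}
The product is parallelizable because $T\Sigma_j\oplus\R$ is trivial. Suppose that it embeds in codimension $\ell-3$, and let $\xi$ be the restriction of the normal bundle to $\Sigma_j$. The bundle $\xi$ is stably trivial, so its clutching class in $\pi_{n-1}SO_{\ell-3}$ comes from $\pi_nV_{\ell-3}$. By Theorem~\ref{t:stiefel}, the bundle $\xi\oplus\R^{\ell}$, of rank $n-3$, is trivial. Since $r\leq\ell$, this is the normal bundle of $\Sigma_j\subset\R^{d+\ell-3}\subset\R^{2n-3}$.

By the Pontryagin--Thom construction, some element of the coset $\eta_j+J(\pi_nSO)$ then comes from $\pi_nF_{n-3}$. The map $\pi_nSO\to\pi_nV_{n-3}$ factors through $\pi_nV_{\ell-3}$, so it is zero by Theorem~\ref{t:stiefel}. Hence $\pi_nSO_{n-3}\to\pi_nSO$ is onto, and all of $J(\pi_nSO)$ comes from $\pi_nF_{n-3}$. Therefore $\eta_j$ does too, contrary to \eqref{eq:origin}.
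\end{proof}

\appendix

\section{Connection to diffeomorphisms of discs}\label{s:app}

A family of diffeomorphisms of a disc can be assembled into one diffeomorphism of a larger disc, and hence into a homotopy sphere. This defines the \textit{Gromoll map}
$$\pi_{n-q-1}\mathrm{Diff}_\partial(D^q)\longrightarrow\Theta_n .$$
Its image grows with $q$, and these images form the Gromoll filtration of $\Theta_n$.

\begin{proposition}
Let $n=2\ell=2^j$ with $j\geq4$. If $q\leq\ell-2$, then $\Sigma_j$ is not in the image of the Gromoll map.
\end{proposition}

\begin{proof}
We may assume that $q=\ell-2\geq6$. Morlet's equivalence $\mathrm{Diff}_\partial(D^q)\simeq\Omega^{q+1}(PL_q/O_q)$ identifies the Gromoll map with the stabilization $\pi_n(PL_q/O_q)\to\pi_n(PL/O)=\Theta_n$; see \cite[Section~2]{CS}. Suppose that $\Sigma_j$ lies in the image. Passing to underlying spherical fibrations lifts its class in $\pi_n(F,SO)$ to $\pi_n(G_q,SO_q)$. By Levine's criterion, recalled in the proof of Proposition~\ref{p:crit}, $\Sigma_j$ embeds in $\R^{n+q}=\R^{3\ell-2}$. This contradicts Theorem~\ref{t:lower}.
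\end{proof}

\end{document}
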